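\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage,cite}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[thm]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sP}{\mathsf{p}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}

\title{Mobility and diffusion of regular polarons at strong coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

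\begin{document}
\maketitle

\begin{abstract}
We consider a particle of fixed mass coupled to a thermal phonon field through a smooth form factor supported in a momentum shell, and determine its transport coefficients at strong coupling. As the coupling constant $\alpha$ tends to infinity, the Kubo mobility is given by the Drude formula and the mean square displacement by the Ornstein--Uhlenbeck formula. The inertial mass in these formulas is the Landau--Pekar mass, which is of order $\alpha$. The friction coefficient has a finite, strictly positive limit, which we express through the phase shift for the scattering of phonons off the self-trapped particle. The results hold in every dimension and at every positive temperature. They are uniform for times up to an arbitrary power of $\alpha$, and hence extend far into the diffusive regime.
\end{abstract}

\section{Introduction and main results}

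\subsection{The model}
An electron in a polar crystal carries a deformation of the lattice with it. Landau and Pekar \cite{LP} computed the inertia of this deformation at strong coupling. The mass is one of two quantities that determine the electronic conductivity, for whose sake the model was introduced. The other is the friction exerted by thermal phonons. In this paper we derive both from the Schr\"odinger dynamics, for Hamiltonians of the form
\begin{equation}\label{ham}
\mathbb H=\frac{p^2}{2m}+\int\epsilon(k)a_k^\dagger a_k\,dk+\sqrt\alpha\int v(k)\big(a_ke^{ik\cdot x}+a_k^\dagger e^{-ik\cdot x}\big)dk,
\end{equation}
where $x\in\R^d$, $d\ge1$, and $p=-i\nabla_x$. The mass $m$ is fixed and $\alpha$ is large.

Throughout, we make the following assumptions. The form factor $v$ is real, radial and smooth. It vanishes outside a shell $\Sigma=\{r_1\le|k|\le r_2\}$, $0<r_1<r_2$, and has no zeros in the interior of $\Sigma$. The dispersion relation $\epsilon$ is radial, smooth and positive near $\Sigma$, and its radial derivative $\epsilon'$ is positive on $[r_1,r_2]$. The modes outside $\Sigma$ are decoupled, and we discard them.

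Such Hamiltonians are regular in the sense of My\'sliwy and Seiringer \cite{MS}, who studied the limit $\alpha\to\infty$ at zero temperature. Let
\begin{equation}\label{consts}
\kappa=\frac2d\int\frac{k^2v^2}{\epsilon}\,dk,\qquad \omega=\sqrt{\frac{\alpha\kappa}{m}},\qquad M=\frac2d\int\frac{k^2v^2}{\epsilon^3}\,dk .
\end{equation}
They showed that the ground state energy is that of a particle oscillating with frequency $\omega$ in a well of its own making. For dispersion relations of superfluid type they also showed that the energy needed to reach total momentum $P$ is asymptotically $P^2/(2\alpha M)$ when $\alpha^{1/2}\ll|P|\ll\alpha$. Thus $\alpha M$ is the Landau--Pekar mass of the model; $M$ is denoted by $M^{\rm Pek}$ in \cite{MS}. For the Fr\"ohlich model, the Landau--Pekar formula for the curvature of the ground state energy was proved in \cite{BS,Brooks}. These results are static, and give no information on transport.

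\subsection{Basic considerations and definitions}
Fix an inverse temperature $0<\beta<\infty$, and put $n=(e^{\beta\epsilon}-1)^{-1}$, $n_+=1+n$, $n_-=n$. We use the Araki--Woods representation \cite{AW} on the Fock space $\mathcal F$ over $L^2(\Sigma)\oplus L^2(\Sigma)$, with annihilation operators $A_{k,\pm}$ and
$a_k=\sqrt{n_+}A_{k,+}+\sqrt{n_-}A_{k,-}^\dagger$. The field seen from the particle is $\phi(f)=A(f)+A(f)^*$, where
\begin{equation}
A(f)=\int\big(\sqrt{n_+}\,f\,e^{ik\cdot x}A_{k,+}+\sqrt{n_-}\,\bar f\,e^{-ik\cdot x}A_{k,-}\big)dk .
\end{equation}
The dynamics $\tau_t(O)=e^{it\bL}Oe^{-it\bL}$ on $L^2(\R^d)\otimes\mathcal F$ is generated by
\begin{equation}
\bL=\frac{p^2}{2m}+\mathbb F+\sqrt\alpha\,\phi(v),\qquad \mathbb F=\sum_\pm\pm\int\epsilon\,A_{k,\pm}^\dagger A_{k,\pm}\,dk .
\end{equation}
The translation invariant observables form the von Neumann algebra $\mathfrak A$ generated by the operators $e^{iy\cdot p}$ and $e^{i\phi(f)}$. On $\mathfrak A$ the interacting dynamics has a $\beta$-KMS state $\langle O\rangle=\langle\Psi,O\Psi\rangle$, whose construction we recall in Section~\ref{sec:eq}. We study two quantities in this state.
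\begin{enumerate}
\item The \emph{mean square displacement} is
\begin{equation}
\big\langle|x(t)-x(0)|^2\big\rangle=\Big\|\frac1m\int_0^t\tau_s(p)\Psi\,ds\Big\|^2 .
\end{equation}
\item The \emph{mobility} is the linear response of the velocity to a uniform force switched on at rate $\eta>0$. It is defined by Kubo's formula
\begin{equation}
\sigma(\eta)=\frac1m\int_0^\infty e^{-\eta t}\big\langle i[\tau_t(p_1),x_1]\big\rangle\,dt ,
\end{equation}
where $\langle i[O,x_1]\rangle=2\im\langle x_1\Psi,O\Psi\rangle$ for symmetric $O$.
\end{enumerate}
A free particle has $\sigma(\eta)=1/(m\eta)$. A particle of mass $m$ subject to linear friction $\gamma$ has $\sigma(\eta)=1/(\gamma+m\eta)$.

\subsection{Motivation and statements of the results}

\subsubsection{Semiclassical analysis of the friction}
We first explain heuristically what to expect. If one linearizes the equations of motion around the self-trapped configuration and eliminates the field, the particle acquires a frequency dependent mass $m+\alpha\cM(z)$, where
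\begin{equation}\label{dynmass}
\cM(z)=\frac2d\int\frac{k^2v^2}{\epsilon\,(\epsilon^2-z^2)}\,dk,\qquad \im z>0 .
\end{equation}
We write $\cM(E)$ for the boundary values at real $E$. Since $\cM(0)=M$ is real, there is no friction in the linear theory. There is, however, scattering. For large $\alpha$ the bare mass is negligible, and a phonon of momentum $|k|=r$ is scattered in the $p$-wave with a phase shift $\vartheta(r)$ that does not depend on $\alpha$:
\begin{equation}
\sin\vartheta(r)=-\frac{\im\cM(\epsilon(r))}{|\cM(\epsilon(r))|}.
\end{equation}
A slowly moving scatterer with this phase shift experiences a drag in the thermal phonon gas. Kinetic theory gives the friction coefficient
\begin{equation}\label{gamma}
\gamma=\frac{\beta}{2\pi}\int_{r_1}^{r_2}\frac{r^2\sin^2\vartheta(r)}{\sinh^2(\beta\epsilon(r)/2)}\,\epsilon'(r)\,dr\ \in(0,\infty).
\end{equation}
One therefore expects a Brownian particle of mass $\alpha M$ and friction $\gamma$, with relaxation time $\alpha M/\gamma$. The picture of a strongly coupled polaron slowed down by phonon scattering is well known in physics; see \cite{VME,SH,CNC}, and \cite{FHIP,Kad} for other approaches to the mobility. Our results show that it is correct for \eqref{ham}.

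\subsubsection{The mobility}
\begin{thm}\label{thm1}
For every $N\ge1$ and $\theta>0$ there is a constant $C$ such that, for all $\alpha\ge C$ and $\alpha^{-N}\le\eta\le\alpha^{-1/2}$,
\begin{equation}
\big|(\gamma+\alpha M\eta)\,\sigma(\eta)-1\big|\le C\alpha^{-1/4+\theta}.
\end{equation}
\end{thm}

\begin{rem}
For $\alpha^{-1}\ll\eta\le\alpha^{-1/2}$ we obtain $\sigma(\eta)\sim1/(\alpha M\eta)$, so the Landau--Pekar mass is the inertial mass of the particle. For $\alpha^{-N}\le\eta\ll\alpha^{-1}$ we obtain $\sigma(\eta)\to1/\gamma$. In this range the mobility has a finite, non-zero strong coupling limit, which is independent of $m$.
\end{rem}

\subsubsection{Diffusion}
\begin{thm}\label{thm2}
For every $N\ge1$ and $\theta>0$, uniformly for $\alpha^{1/2}\le t\le\alpha^N$ as $\alpha\to\infty$,
\begin{equation}
\big\langle|x(t)-x(0)|^2\big\rangle=\frac{2d}{\beta\gamma}\Big(t-\frac{\alpha M}{\gamma}\big(1-e^{-\gamma t/(\alpha M)}\big)\Big)\Big(1+O(\alpha^{-1/4+\theta})\Big).
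\end{equation}
\end{thm}

This is the mean square displacement of the Ornstein--Uhlenbeck theory \cite{UO}. The motion is ballistic for $t\ll\alpha$. For $t\gg\alpha$ it is diffusive, and the diffusion constant $1/(\beta\gamma)$ obeys the Einstein relation.

\begin{rem}
The closest rigorous results known to us are the following. Holley \cite{Hol} and D\"urr, Goldstein and Lebowitz \cite{DGL} derived the Ornstein--Uhlenbeck process for a heavy classical particle in an ideal gas, on the time scale of the relaxation. For a quantum particle coupled to phonons, Erd\H{o}s \cite{Erd} derived a linear Boltzmann equation in the weak coupling limit. De Roeck and Fr\"ohlich \cite{DF} and De Roeck and Kupiainen \cite{DK} proved diffusion for all times for a weakly coupled, heavy lattice particle with internal states. The rigorous theory of strongly coupled polaron dynamics, see e.g.\ \cite{LMRSS}, concerns zero temperature and times of the order of the phonon period. Here the coupling is strong, the large mass is generated by the interaction, and the times exceed the relaxation time by any power of $\alpha$.
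\end{rem}

\begin{rem}
We do not treat the limits $t\to\infty$ or $\eta\to0$ at fixed $\alpha$, and the constants are not uniform in $\beta$. The assumptions on $v$ and $\epsilon$ are used in an essential way. They make all coupled phonons faster than the polaron, and they exclude localized phonon modes. In particular, the Fr\"ohlich model is not covered.
\end{rem}

There are three time scales: $\alpha^{-1/2}$ for the oscillation in the well, $1$ for the passage of a phonon, and $\alpha$ for the relaxation of the momentum. We eliminate them in turn by adding correctors to observables, in the spirit of the perturbed test function method \cite{PSV}. No Markov property is available. Its place is taken by Lemma~\ref{lem:causal}, which says that phonons approaching the polaron are still in equilibrium, to all orders in $\alpha^{-1}$. The idea of exploiting the slowness of the particle relative to the bosons is familiar from scattering theory \cite{FGS}. Stationarity reduces all other errors to equilibrium moments.

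The rest of the paper contains the proofs. We put $\mu=\alpha^{-1/4}$ and $g=v/\epsilon$, and write $\dot O=i[\bL,O]$ and $\re O=(O+O^*)/2$. Repeated indices are summed, and $\bj$ denotes a multi-index. The letters $c,C$ stand for positive constants independent of $\alpha$ and $t$.

\section{Proofs}

\subsection{The equilibrium state}\label{sec:eq}
Let $\Omega$ be the vacuum and $\cN$ the number operator of $\mathcal F$. The total momentum
$P=p+\sum_\pm\pm\int kA_{k,\pm}^\dagger A_{k,\pm}dk$ commutes with $\bL$ and with $\mathfrak A$. Put
\begin{equation}
\bK_0=\frac{p^2-P^2}{2m}+\mathbb F,\qquad \Psi_0=e^{-mx^2/\beta}\otimes\Omega .
\end{equation}
The algebra $\mathfrak A$ is the crossed product of the Araki--Woods algebra by the translations. By the theory of dual weights \cite[Ch.~X]{Tak}, $\Psi_0$ is cyclic and separating for $\mathfrak A$, with modular operator $e^{-\beta\bK_0}$. Its modular conjugation $J$ satisfies $JpJ=P$, and $J\phi(f)J$ is a field operator on $\mathcal F$ that does not depend on $x$.

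We use the following result of Derezi\'nski, Jak\v si\'c and Pillet \cite[Secs.~3 and 5]{DJP}. Let $W$ be self-adjoint and affiliated with $\mathfrak A$, with $\Psi_0\in D(e^{-\beta W/2})$. Suppose that $\bK_1=\bK_0+W$ and $\bK=\bK_0+W-JWJ$ are essentially self-adjoint on the intersections of the domains of the summands. Then $\Psi_0\in D(e^{-\beta\bK_1/2})$, and the unit vector $\Psi\propto e^{-\beta\bK_1/2}\Psi_0$ is cyclic and separating, with modular data $J$ and $e^{-\beta\bK}$. Moreover, $\bK$ and $\bK_1$ generate the same dynamics on $\mathfrak A$.

We take $W=\sqrt\alpha\phi(v)$, which has a Gaussian distribution in $\Psi_0$. Let $\mathcal D$ be the space of vectors with $\|e^{j\cN}(1+p^2)^j\psi\|<\infty$ for all $j$. The perturbations are linear in the fields and $\bK_0$ commutes with $\cN$ and $p$. Hence the Dyson series for $e^{it\bK_1}$, $e^{it\bK}$ and $e^{it\bL}$ converge in $\mathcal D$, and $\mathcal D$ is an invariant core for the three generators. All unbounded operators below are considered on $\mathcal D$. Since $\bK_1=\bL-P^2/2m$, the vector $\Psi$ defines a KMS state for $\tau_t$.

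Write $\Psi_t=e^{-it\bL}\Psi$. The closure of a polynomial $O$ in $p$ and the fields is affiliated with $\mathfrak A$. We shall see in a moment that $\Psi\in\mathcal D$. Therefore
\begin{equation}\label{kms}
\|O\Psi_t\|=\|O\Psi\|,\qquad \tau_t(O)\Psi=e^{it\bK}O\Psi,\qquad e^{-\beta\bK/2}O\Psi=JO^*\Psi .
\end{equation}

For $0\le s\le\beta/2$, the vector $\Psi(s)=e^{-s\bK_1}\Psi_0$ is given by the Feynman--Kac formula
\begin{equation}\label{FK}
\begin{split}
\Psi(s)(x)=e^{-mx^2/\beta}\,\mathbb E_x\exp\Big(&\alpha\int_{0\le r\le r'\le s}w(r'-r,X_r-X_{r'})\,dr\,dr'\\
&-\sqrt\alpha\sum_\pm\int_0^s\!\!\int\sqrt{n_\pm}\,v\,e^{\mp(r\epsilon+ik\cdot X_r)}A_{k,\pm}^\dagger\,dk\,dr\Big)\Omega .
\end{split}
\end{equation}
Here $X$ is the Brownian bridge with variance parameter $1/m$ from $X_0=x$ to $X_{\beta/2}=0$, and
\[
w(r,y)=\int v^2\big(n_+e^{-r\epsilon}+n_-e^{r\epsilon}\big)\cos(k\cdot y)\,dk .
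\]
Indeed, by Wick's theorem the power series of the right side in $\sqrt\alpha$ is the Dyson series of the left side. It converges in $\mathcal D$, also after multiplication by powers of $x$. Its sum thus solves $\partial_s\Psi(s)=-\bK_1\Psi(s)$, and is identified by applying spectral projections of $\bK_1$.

\begin{lemma}\label{lem:x}
We have $x\Psi=-\frac im\int_0^{\beta/2}e^{-s\bK}p\Psi\,ds$.
\end{lemma}
\begin{proof}
The vector $\varphi(s)=x\Psi(s)+\frac im(\frac\beta2-s)P\Psi(s)$ vanishes at $s=0$. Since $[\bK_1,x]=-\frac im(p-P)$, it satisfies $\partial_s\varphi=-\bK_1\varphi-\frac imp\Psi(s)$. Let $\chi$ be a spectral projection of $\bK_1$ for a bounded interval. Duhamel's formula gives
\[
\chi x\Psi=-\frac im\int_0^{\beta/2}\chi e^{-s\bK_1}p\,e^{s\bK_1}\Psi\,ds .
\]
For $O\in\mathfrak A$ we have $\chi e^{-s\bK_1}Oe^{s\bK_1}\Psi=\chi e^{-s\bK}O\Psi$, by analytic continuation from imaginary $s$. This extends to $O=p$ by truncation, using \eqref{kms} and $e^{s\bK_1}\Psi\in D(p)$.
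\end{proof}

\subsection{Equilibrium bounds}
In a scalar product of two vectors \eqref{FK}, the two bridges combine to a loop on $\R/\beta\mathbb Z$. Let $\mathbb W$ be the law of the Brownian loop, modulo translations. The loop is distributed according to
\[
d\mathbb P=Z^{-1}e^{-S}d\mathbb W,\qquad S(X)=\frac\alpha2\int_0^\beta\!\!\int_0^\beta\big(w(|s-t|,0)-w(|s-t|,X_s-X_t)\big)ds\,dt .
\]
We denote the time average of the loop by $\bar X$.

\begin{lemma}\label{lem:path}
For every $j\ge1$, every $s$ and every $K\in L^2(0,\beta)$,
\[
\|X_s-\bar X\|_{L^j(\mathbb P)}\le C_j\mu,\qquad \Big\|\int_0^\beta K(r)(X_r-\bar X)\,dr\Big\|_{L^j(\mathbb P)}\le C_j\mu^2\|K\|_2 .
\]
\end{lemma}
\begin{proof}
Let $r_0=\min(1,1/r_2)$ and $\mathcal C=\{\diam X\le r_0\}$. This set is convex and symmetric, and $S-c\alpha\int|X-\bar X|^2$ is convex on it. Hence $\mathbb P(\,\cdot\,|\,\mathcal C)$ has an even log-concave density with respect to the Gaussian measure proportional to $\exp(-c\alpha\int|X-\bar X|^2)\,d\mathbb W$. Under the latter, the $l$-th Fourier mode has variance at most $C/(l^2+\alpha)$, which gives both bounds. By the Brascamp--Lieb inequality \cite[Thm.~5.1]{BL}, multiplying a centered Gaussian measure by an even log-concave density does not increase the absolute moments of linear functionals. So the bounds hold for $\mathbb P(\,\cdot\,|\,\mathcal C)$.

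Since $S\le C\alpha\int|X-\bar X|^2$, we have $Z\ge e^{-C\sqrt\alpha}$. Thus the moments of $\diam X$ grow at most polynomially in $\alpha$, and it remains to show that $\mathbb P(\mathcal C^c)\le Ce^{-c\sqrt\alpha}$.

Let $U(y)=\min(y^2,1)$. Then $U(y+y')\le2U(y)+2U(y')$ and $cU(y)\le w(r,0)-w(r,y)\le CU(y)$. By the bound on $Z$, there is a constant $C_0$ such that
\begin{equation}\label{rough}
\iint U(X_s-X_t)\,ds\,dt\le C_0\mu^2
\end{equation}
outside an event of probability $e^{-\sqrt\alpha}$. Fix a small $\rho>0$, put $h=2C_0\mu^2/\rho$, and call $s$ \emph{good} if $\int U(X_s-X_t)dt\le\rho$. Under \eqref{rough}, the times that are not good have measure at most $h/2$, and positions at good times differ by at most $C\sqrt\rho$. If also $\diam X>r_0$, there is a time $t_0$ at which $X$ has distance more than $r_0/3$ from all these positions. The pairs of good times $a\in[t_0-2h,t_0-h]$, $b\in[t_0+h,t_0+2h]$ have measure at least $h^2/4$. By Fubini's theorem, it suffices to consider a fixed interval $I=[a,b]$ with $2h\le|I|\le4h$, and to bound the probability that \eqref{rough} holds, $a$ and $b$ are good, and $\sup_I|X-X_a|>r_0/3$.

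On this event there is a point $y$, determined by the path outside $I$, such that $\int_{I^c}U(X_t-y)dt\le C\mu^2$ and $|X_a-y|+|X_b-y|\le C\sqrt\rho$. Given such an outside path, the path in $I$ is a Brownian bridge weighted by $e^{-S_I}$, where
\[
c\alpha\int_IU(X_s-y)\,ds-C_\rho\le S_I\le C\alpha\int_IU(X_s-y)\,ds+C_\rho .
\]
Shift the bridge by the path that moves from $X_a$ to $y$ in time $\mu^2$, rests there, and moves to $X_b$ in time $\mu^2$. Jensen's inequality then shows that the bridge expectation of $e^{-S_I}$ is at least $\exp(-C\rho\sqrt\alpha-C_\rho)$. On the other hand, the event requires a crossing of $\{r_0/8\le|X-y|\le r_0/4\}$. If the crossing takes longer than $\mu^2$, then $S_I\ge c\sqrt\alpha-C_\rho$. A faster crossing has bridge probability at most $C_\rho e^{-c\sqrt\alpha}$. The conditional probability is therefore at most $C_\rho e^{-(c-C\rho)\sqrt\alpha}$, with $c,C$ independent of $\rho$. Choosing $\rho$ small completes the proof.
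\end{proof}

Test functions will be smooth, complex-valued and supported in $\Sigma$. Define
\[
\lambda(f)=2\re\int fg,\qquad \ell_j(f)=\lambda(ik_jf),\qquad b(f)=\phi(f)+\mu^{-2}\lambda(f),
\]
so that $b$ is the field with the classical deformation removed. The rescaled oscillator variables are
\[
\sP_j=\mu p_j,\qquad \sq_j=\frac\mu\kappa\,b(ik_jv).
\]
Since $\ell_j(ik_lv)=-\kappa\delta_{jl}$, the map $\sR f=f+\kappa^{-1}\ell_j(f)\,ik_jv$ projects onto $\ker\ell$, and
\begin{equation}\label{bsplit}
b(f)=b(\sR f)-\mu^{-1}\sq_j\ell_j(f).
\end{equation}
Put $\partial_jO=i[p_j,O]$ and $O'=i[\mathbb F+\sqrt\alpha\phi(v),O]$. Direct computation gives $[b(f),b(h)]=2i\im\int f\bar h$ and, for $\bj\ne0$,
\begin{equation}\label{rules}
b(f)'=b(-i\epsilon f),\qquad \partial^{\bj}b(f)=b\big((ik)^{\bj}f\big)-\mu^{-2}\lambda\big((ik)^{\bj}f\big),\qquad \dot O=\frac1{2m}\{p_j,\partial_jO\}+O' .
\end{equation}

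\underline{\emph{Orders of magnitude}}: Let $T=\alpha^\varepsilon$, where $\varepsilon>0$ is chosen small at the very end. An $\alpha$-dependent test function has \emph{scale} $a\in\mathbb N_0$ if $\|f\|_{C^j}\le C_jT^{aj+C}$ for all $j$. Let $\cP$ be the algebra of ($\alpha$-dependent) integrals, against complex measures of total variation at most $CT^C$, of products of a bounded number of the \emph{generators}
\[
\sP_j,\qquad \sq_j,\qquad b(f)\ \text{ with }\ \ell(f)=0 .
\]
The test functions must have some scale, uniformly over the domain of integration. We write $\cO(\mu^j)$ for an element of $\mu^j\cP$. For a number, this means that it is bounded by $CT^C\mu^j$. The exponents of $T$ never depend on $\varepsilon$, although the prefactors may. A number that is $O(T^{-j})$ for all $j$ is $\cO(\mu^j)$ for all $j$.

By \eqref{bsplit} and \eqref{rules}, $\partial_j$ maps $\cP$ into $\mu^{-1}\cP$, the time derivative maps $\cP$ into $\mu^{-2}\cP$, and
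\begin{equation}\label{osc}
\mu^2\dot\sP=-\kappa\sq,\qquad \mu^2\dot\sq=\frac{\sP}m+\cO(\mu^2),\qquad i[\sP_j,\sq_l]=\delta_{jl}+\cO(\mu^2).
\end{equation}

\begin{lemma}\label{lem:mom}
For $O\in\cP$ we have $\|O\Psi\|=\cO(1)$. If $O$ is built from fixed test functions and bounded coefficients, then $\|O\Psi\|\le C$.
\end{lemma}
\begin{proof}
We must bound the expectations of monomials. By \eqref{bsplit} and \eqref{rules}, all factors $\sP$ can be moved to the left, at the price of monomials with bounded coefficients. By the Cauchy--Schwarz inequality, it suffices to treat monomials in the fields alone and in $\sP$ alone.

By \eqref{FK}, the moments of the fields are given by Wick's formula with the free thermal covariance and the random complex mean
\[
\sqrt\alpha\int_0^\beta\!\!\int v\Big(n_+e^{-r\epsilon}f\,\big(1-e^{ik\cdot(X_0-X_r)}\big)+n_-e^{r\epsilon}\bar f\,\big(1-e^{-ik\cdot(X_0-X_r)}\big)\Big)dk\,dr
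\]
for $b(f)$, averaged with respect to $\mathbb P$. By Taylor's theorem this mean equals
\[
\sqrt\alpha\Big(\int_0^\beta K_f(r)\cdot(X_r-\bar X)\,dr-\ell(f)\cdot(X_0-\bar X)+O\Big(\|f\|_\infty\int_0^\beta|X_r-X_0|^2dr\Big)\Big),
\]
with $|K_f|\le C\|f\|_\infty$. By Lemma~\ref{lem:path}, its $L^j$-norms are at most $C(\|f\|_\infty+\mu^{-1}|\ell(f)|)$. This settles the field monomials.

In $\langle e^{iy\cdot\sP}\rangle$ the path has a jump of size $\mu y$ at time $0$. Write it as $X+\mu y\varphi$, where $X$ is a loop and $\varphi(s)=(1-s/\mu^2)_+$. Then
\[
\langle e^{iy\cdot\sP}\rangle=\int\exp\Big(\frac m\mu\,y\cdot(X_{\mu^2}-X_0)-\frac m2y^2-S(X+\mu y\varphi)+S(X)\Big)d\mathbb P .
\]
At $y=0$, the first derivative of $S(X+\mu y\varphi)$ is at most $C\alpha\mu\iint|\varphi(s)-\varphi(t)||X_s-X_t|$, which is bounded in every $L^j$ by Lemma~\ref{lem:path}. The derivatives of order $l\ge2$ are at most $C\alpha\mu^{l+2}\le C$. Hence all moments of $\sP$ are bounded.
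\end{proof}

\subsection{Slow and fast variables}
We now construct the displacement $\zeta$ of the particle from the bottom of the well, the field $c(f)$ seen from the bottom of the well, and the momentum $\sqrt\alpha\,\Pi$ of the polaron. Let $s_0=(4m\kappa)^{-1/2}$, which is the ground state variance of the oscillator \eqref{osc}.

\begin{lemma}\label{lem:slow}
There are symmetric $\zeta_j,\Pi_j\in\cP$, built from fixed test functions, and operators $c(f)\in\cP$, real-linear in $f$, with the following properties.
\begin{enumerate}
\item[(i)] With $V=-c(\epsilon kv)/\kappa$,
\[
\zeta=\mu\sq+\cO(\mu^3),\qquad \frac pm=\dot\zeta+\mu^2V+\cO(\mu^3).
\]
\item[(ii)] Modulo $\cO(\mu)$, the operator $c(f)$ commutes with $\sP$ and $\sq$, and
\begin{equation}\label{cb}
c(f)=b(\sR f)-\tfrac12(\sq_j\sq_l+s_0\delta_{jl})\lambda(k_jk_lf)+\cO(\mu).
\end{equation}
If $\ell(f)=0$, then
\begin{equation}\label{cdot}
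\dot c(f)=c(-i\sR_\epsilon f)-\tfrac12(\sq_j\sq_l-s_0\delta_{jl})\lambda(-i\epsilon k_jk_lf)+\cO(\mu),
\end{equation}
where $-i\sR_\epsilon f$ stands for $\sR(-i\epsilon f)$.
\item[(iii)] We have $\Pi=-c(kg)+\cO(\mu)$, $[\Pi_j,\cP]\subset\mu^2\cP$ and $i[\Pi_j,x_l]=\mu^2\delta_{jl}+\cO(\mu^4)$. Moreover $\dot\Pi=\mu^2\xi$, where
\begin{equation}\label{xi}
\xi_j=-V_l\,c(ik_lk_jg)+\tfrac12\sq_l\sq_{l'}\,c(ik_lk_{l'}k_jv)+\cO(\mu).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
\underline{\emph{The center of the well}}: The operators $b((ik)^{\bj}v)$ commute with each other. By parity, they are $\cO(1)$ for even $|\bj|$ and $\cO(\mu^{-1})$ for odd $|\bj|$, and $b((ik)^{\bj}v)'=\cO(1)$ in both cases. Also $\lambda((ik)^{\bj}v)=0$ for odd $|\bj|$. For $\zeta=\cO(\mu)$ in the algebra generated by these operators, define
\[
O^\sharp=\sum_{|\bj|\le8}\frac{(-\zeta)^{\bj}}{\bj!}\,\partial^{\bj}O .
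\]
As a polynomial in $\zeta$, the vector $b(ikv)^\sharp$ has Jacobian $-\kappa\mu^{-2}\mathbf 1+\cO(1)$, and it equals $\kappa\mu^{-1}\sq$ at $\zeta=0$. Starting from $\zeta=0$, apply the map $\zeta\mapsto\zeta+\mu^2\kappa^{-1}b(ikv)^\sharp$ three times. Each step gains $\mu^2$, and we obtain
\[
\zeta=\mu\sq+\cO(\mu^3),\qquad b(ikv)^\sharp=\cO(\mu^5).
\]
For every $f$, the Taylor sum telescopes:
\[
\partial_jb(f)^\sharp=(\delta_{jl}-\partial_j\zeta_l)\,(\partial_lb(f))^\sharp+\cO(\mu^6).
\]
For $f=ikv$ the left side is $\cO(\mu^4)$ and $(\partial b(f))^\sharp=\kappa\mu^{-2}\mathbf 1+\cO(1)$. It follows that $\partial_j\zeta_l=\delta_{jl}+\cO(\mu^6)$, and then that $\partial_jb(f)^\sharp=\cO(\mu^4)$ for all $f$. By \eqref{rules},
\begin{equation}\label{u}
u:=\frac pm-\dot\zeta=-\zeta'+\cO(\mu^5)=-\frac{\mu^2}\kappa\,b(\epsilon kv)+\cO(\mu^3).
\end{equation}

\underline{\emph{The field}}: Define
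\[
c(f)=b(f)^\sharp-\frac\mu\kappa\,\sP_j\ell_j(-i\epsilon f)-\frac{s_0}2\lambda(k^2f).
\]
Expanding $b(f)^\sharp$ to second order with \eqref{bsplit} and \eqref{rules} gives \eqref{cb}. In particular $c(f)=c(\sR f)+\cO(\mu)$ and $c(\epsilon kv)=b(\epsilon kv)+\cO(\mu)$, which proves (i). The commutation statement follows from $\partial b(f)^\sharp=\cO(\mu^4)$ and $[\sq,b(f)]=\cO(\mu)$. The latter bound also gives $[\zeta_j,\zeta'_l]=\cO(\mu^4)$. Thus
\begin{equation}\label{master}
\begin{split}
\big(b(f)^\sharp\big)^{\displaystyle\cdot}={}&\sum_{|\bj|\le8}\frac{(-\zeta)^{\bj}}{\bj!}\,b\big(-i\epsilon(ik)^{\bj}f\big)+u_l\big(b(ik_lf)^\sharp-\mu^{-2}\ell_l(f)\big)\\
&+\tfrac12[\zeta_j,\zeta_l']\,\partial_j\partial_lb(f)+\cO(\mu^3).
\end{split}
\end{equation}
If $\ell(f)=0$, all terms after the sum are $\cO(\mu^2)$. The sum equals
\[
b(-i\epsilon f)^\sharp-\mu^{-1}\sq_j\ell_j(-i\epsilon f)-\tfrac12\sq_j\sq_l\lambda(-i\epsilon k_jk_lf)+\cO(\mu).
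\]
By \eqref{osc}, its second term is cancelled by the derivative of the $\sP$-term in $c(f)$. This proves \eqref{cdot}.

\underline{\emph{The momentum}}: Take $f=k_jg$ in \eqref{master}. Then $\lambda((ik)^{\bj}f)=0$ for all $\bj$, so the commutator term is $\cO(\mu^4)$. Since $\mu\dot\sP_j=-b(ik_jv)$, the derivative of $\mu\sP_j-b(k_jg)^\sharp$ is
\[
-\zeta_l\,b(-k_lk_jv)+\tfrac12\zeta_l\zeta_{l'}\,b(-ik_lk_{l'}k_jv)-u_l\,b(ik_lk_jg)^\sharp+\cO(\mu^3).
\]
Inserting the definition of $\sharp$, one checks that the first two terms equal
\[
-\mu\sq_l\,b(-k_lk_jv)^\sharp-\tfrac12\mu^2\sq_l\sq_{l'}\,b(-ik_lk_{l'}k_jv)^\sharp+\cO(\mu^3).
\]
The operator $b(-k_lk_jv)^\sharp$ has derivative $\cO(1)$, by \eqref{master}. Hence
\[
\Pi_j=\re\Big(\mu\sP_j-b(k_jg)^\sharp-\frac{\mu^3}\kappa\,\sP_l\,b(-k_lk_jv)^\sharp\Big)
\]
satisfies \eqref{xi}; the leading terms there are symmetric modulo $\cO(\mu)$, by parity. The formula for $[\Pi_j,x_l]$ is immediate. Finally,
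\[
\Pi_j=\mu\sP_j-b(k_jg)+\mu\sq_l\,b(ik_lk_jg)+\cO(\mu^2).
\]
Modulo $\cO(\mu^2)$, the commutators $i[\,\cdot\,,b(f)]$ of these three terms are
\[
-\ell_j(f)+\mu\sq_l\lambda(k_lk_jf),\qquad \ell_j(f),\qquad -\mu\sq_l\lambda(k_lk_jf),
\]
and their commutators $i[\sP_l,\,\cdot\,]$ are $0$, $-\mu b(ik_lk_jg)$ and $\mu b(ik_lk_jg)$. Both sums vanish, so $[\Pi_j,\cP]\subset\mu^2\cP$.
\end{proof}

Let $\sz=(\sq+2is_0\sP)/(2\sqrt{s_0})$ be the annihilation operator of the oscillator. By \eqref{osc}, $\dot\sz=-i\omega\sz+\cO(1)$. By Lemma~\ref{lem:slow}(ii), every element of $\cP$ is, modulo $\cO(\mu)$, an integral of terms
\begin{equation}\label{normal}
(\sz^*)^{\bj}\,B\,\sz^{\bj'},\qquad B\ \text{a product of operators }c(f)\text{ with }\ell(f)=0 .
\end{equation}
Note that $\dot B=\cO(1)$. The next lemma says that the oscillator is in its ground state.

\begin{lemma}\label{lem:fast}
For every $j$ there is $\tilde\sz=\sz+\cO(\mu)$ such that $\|O\tilde\sz\Psi\|=\cO(\mu^j)$ for all $O\in\cP$.
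\end{lemma}
\begin{proof}
The map $\Theta O=\dot O/(i\omega)$ preserves $\cP$. Modulo $\cO(\mu)$, it multiplies \eqref{normal} by the integer $|\bj|-|\bj'|$. So every $O\in\cP$ is mapped into $\mu\cP$ by some polynomial in $\Theta$ with integer roots. Iterating, we find a non-zero polynomial $\pi$ with $\pi(\Theta)\sz=\cO(\mu^{2j})$. Write $\pi(y)=(y+1)^l\pi_1(y)$, normalized so that $\pi_1(-1)=1$, and put $\tilde\sz=\pi_1(\Theta)\sz$. Then $\tilde\sz=\sz+\cO(\mu)$, and by \eqref{kms} and Lemma~\ref{lem:mom}
\[
\|(1+\bK/\omega)^l\,\tilde\sz\Psi\|=\cO(\mu^{2j}),\qquad \|\mathbf 1(\bK<-\omega/2)\,\tilde\sz\Psi\|\le e^{-\beta\omega/4}\|\tilde\sz^*\Psi\| .
\]
Hence $\|\tilde\sz\Psi\|=\cO(\mu^{2j})$. Now use $\|O\tilde\sz\Psi\|^2\le\|\tilde\sz\Psi\|\,\|O^*O\tilde\sz\Psi\|$.
\end{proof}

\subsection{Incoming phonons}
Equation \eqref{cdot} leads to the linear flow $\partial_sf_s=\sR(-i\epsilon f_s)$ on $\ker\ell$. This space is the direct sum of the real span of the functions $k_jg$, which are stationary, and of
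\[
\mathfrak k=\Big\{f\in\ker\ell:\ \re\int f\,k_jg/\epsilon=0\ \text{ for all }j\Big\}.
\]
For instance,
\begin{equation}\label{Vsplit}
V_l=\Pi_l/M+c(f^l)+\cO(\mu),\qquad f^l=k_lg/M-\epsilon k_lv/\kappa\in\mathfrak k .
\end{equation}
We call a test function \emph{incoming} if it has the form $e^{-iT^{a+1}\epsilon}f$ with $f$ of scale $a$. It describes a wave packet that will reach the particle after a time $T^{a+1}$. Since $\nabla\epsilon\ne0$ on $\Sigma$, its integral against any fixed smooth function is $O(T^{-j})$ for all $j$.

\begin{lemma}\label{lem:scat}
Let $f\in\mathfrak k$ have scale $a$. Then $f_s$ has scale $a+1$, uniformly for $0\le s\le T^{a+1}$. There is a function $f^{\rm in}$ of scale $a$ such that, for $s=T^{a+1}$,
\begin{equation}\label{inc}
c(f_s)=\phi(e^{-is\epsilon}f^{\rm in})+\cO(\mu).
\end{equation}
We have $(f_s)^{\rm in}=e^{-is\epsilon}f^{\rm in}$. If $f$ is even, then $f^{\rm in}=f$, and $(f^l)^{\rm in}=k_lg/\cM(\epsilon)$.
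\end{lemma}
\begin{proof}
The flow has the form
\[
f_s=e^{-is\epsilon}\Big(f+ik_jv\int_0^se^{ir\epsilon}\psi_j(r)\,dr\Big),
\]
with real functions $\psi_j$. The constraint $\ell(f_s)=0$ reads
\[
\varphi_j(s)+\int_0^s\!\!\int\frac{k_1^2v^2}\epsilon\cos\big((s-r)\epsilon\big)\,\psi_j(r)\,dk\,dr=0,\qquad \varphi_j(s)=\im\int e^{-is\epsilon}fk_jg .
\]
For the transforms $\hat\psi(z)=\int_0^\infty e^{izs}\psi(s)ds$ this gives $\hat\psi=2\hat\varphi/(iz\cM(z))$.

Let $\rho(E)=\int k_1^2g^2\,\delta(\epsilon-E)\,dk$, a smooth function of compact support. Then $\cM$ is smooth in the closed upper half-plane, and $\im\cM(E)=\pi\rho(E)$ for $E>0$. It has no zeros there. Indeed, its imaginary part is non-zero if $z^2$ is not real or if $|z|$ is real and lies in the interior of $\epsilon(\Sigma)$; in the remaining cases the integrand in \eqref{dynmass} has a fixed sign. The conditions defining $\mathfrak k$ say that $\varphi(0)=0$ and $\hat\varphi(0)=0$. Since $\cM(z)\sim-\kappa/z^2$ at infinity, it follows that $\hat\psi$ is analytic in the upper half-plane, with
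\[
|\partial^j\hat\psi(z)|\le C_j\|f\|_{C^{j+1}}(1+|z|)^{-j-1}
\]
up to the real axis. Hence $|\psi(s)|\le C_j\|f\|_{C^{j+1}}(1+s)^{-j}$ for $j\ge1$.

This gives the statement on the scale of $f_s$. Put $f^{\rm in}=f+ik_jv\hat\psi_j(\epsilon)$. At $s=T^{a+1}$, all $C^l$-norms of $f_s-e^{-is\epsilon}f^{\rm in}$ are $O(T^{-j})$ for all $j$, so \eqref{inc} follows from \eqref{cb}. For even $f$ we have $\varphi=0$. For $f=f^l$ one computes $2\hat\varphi_j=\delta_{jl}(1+z^2\cM/\kappa-\cM/M)$, which gives the last formula.
\end{proof}

From now on we fix $N$ and consider times $0\le t\le\alpha^N$.

\begin{lemma}\label{lem:causal}
If $f$ is incoming, then $\|A(f)\Psi_t\|\le C_j\mu^j$ for every $j$, uniformly for $0\le t\le\alpha^N$.
\end{lemma}
\begin{proof}
\underline{\emph{A priori bounds}}: By \eqref{FK} and Gronwall's inequality, $\|(\cN+1)^j\Psi_t\|\le C_j\alpha^{(2N+1)j}$. The moments of $p$ and $P$ in $\Psi_t$ do not depend on $t$, and $\|P^{\bj}\Psi\|=\|p^{\bj}\Psi\|$. Consequently,
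\begin{equation}\label{apriori}
\text{any product of $p$, $P$ and the $A(h)$, $A(h)^*$, applied to $\Psi_t$, has norm at most $C\alpha^C$.}
\end{equation}
For $O\in\cP$ built from fixed test functions we get, more precisely, $\|\cN^jO\Psi_t\|\le C\alpha^{(2N+1)j+C_O}$. Interpolating with $\|O\Psi_t\|\le C$, for $j\ge C_O$, gives
\begin{equation}\label{Nhalf}
\|\cN^{1/2}O\Psi_t\|\le C\alpha^{N+1}.
\end{equation}
The exponent does not depend on $O$.

\underline{\emph{The pull-through formula}}: We treat the part of $A(f)$ containing $A_{k,+}$. For the other part, change the signs of $k$ and $\epsilon$. Let $Y=x-\mu\sq$ and $\varphi_k(t)=e^{ik\cdot Y}A_{k,+}\Psi_t$. Then
\[
i\partial_t\varphi_k=(\bL+\epsilon(k)+B_k)\varphi_k+\sqrt{\alpha n_+}\,v(k)\,e^{-i\mu k\cdot\sq}\Psi_t,
\]
where
\[
B_k=e^{ik\cdot Y}\bL e^{-ik\cdot Y}-\bL=-k\cdot\dot Y-\tfrac i2[k\cdot Y,k\cdot\dot Y].
\]
The expansion terminates because the last commutator is a polynomial in the $b(k_jk_lv)$. By \eqref{osc}, $B_k$ is a quadratic polynomial in $k$ with symmetric coefficients in $\mu\cP$.

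Conjugation by $e^{ik\cdot Y}$ preserves $\cP$. The commutator of $A_{k,+}$ with an element of $\cP$ is $e^{-ik\cdot x}$ times an element of $\cP$. Thus \eqref{Nhalf} implies
\begin{equation}\label{phimom}
\Big(\int\|O\varphi_k(t)\|^2dk\Big)^{1/2}\le C\alpha^{N+1}
\end{equation}
for every $O$ as above. Replace each coefficient $B$ of $B_k$ by the bounded self-adjoint operator $\chi B\chi$, where $\chi=\mathbf 1(B^*B\le\mu)$, and call the result $\tilde B_k$. We have $B-\chi B\chi=\chi B(1-\chi)+(1-\chi)B$. Markov's inequality and \eqref{phimom} therefore show that $(B_k-\tilde B_k)\varphi_k$ is smaller than any power of $\mu$ in $L^2(dk)$. Up to an error of this kind,
\begin{equation}\label{duh}
\varphi_k(t)=e^{-it\epsilon}\,\mathcal U_k(t)\varphi_k(0)-i\sqrt{\alpha n_+}\,v\int_0^te^{-is\epsilon}\,\mathcal U_k(s)\,e^{-i\mu k\cdot\sq}\Psi_{t-s}\,ds,
\end{equation}
where $\mathcal U_k(s)=e^{-is(\bL+\tilde B_k)}$.

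\underline{\emph{Non-stationary phase}}: Since the coefficients of $\tilde B_k$ have norm at most $\mu^{1/2}$,
\[
\|\partial_k^{\bj}\mathcal U_k(s)\|\le C_{\bj}(1+\mu^{1/2}s)^{|\bj|}.
\]
The $k$-derivatives of $e^{-i\mu k\cdot\sq}\Psi_{t-s}$ are bounded, by \eqref{kms} and Lemma~\ref{lem:mom}. The vector $e^{ik\cdot x}A_{k,+}\Psi$ arises from \eqref{FK} by inserting the factor $-\sqrt{\alpha n_+}\,v\int_0^{\beta/2}e^{-r\epsilon+ik\cdot(X_0-X_r)}dr$. The proof of Lemma~\ref{lem:mom} and H\"older's inequality then give $\|\partial_k^{\bj}\varphi_k(0)\|\le C_{\bj}\sqrt\alpha$.

Integrate \eqref{duh} against an incoming function. The phase is $(T^{a+1}+s)\epsilon(k)$, with $s\ge0$, and has no critical point. Each integration by parts gains a factor
\[
\frac{T^a+\mu^{1/2}s}{T^{a+1}+s}\le T^{-1}+\mu^{1/2}.
\]
Hence $\varphi=\int h(k)\varphi_k(t)\,dk$ is smaller than any power of $\mu$ for every incoming $h$. So is $\sq^{\bj}\varphi$, by \eqref{phimom} and $\|\sq^{\bj}\varphi\|^2\le\|\varphi\|\,\|\sq^{2\bj}\varphi\|$. The vector to be estimated is $\int\sqrt{n_+}\,f\,e^{i\mu k\cdot\sq}\varphi_k(t)\,dk$. Expanding the exponential to high order, and bounding the remainder by \eqref{phimom}, completes the proof.
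\end{proof}

\subsection{The equation for the momentum}
For a unit vector $e$, define
\begin{equation}\label{Lam}
\Lambda_{t,e}(O)=\frac1m\langle e\cdot P\,\Psi_t,O\Psi_t\rangle=\frac1m\big\langle e^{-\beta\bK/2}\,e\cdot p\,\Psi,\,e^{it\bK}O\Psi\big\rangle .
\end{equation}
The two expressions agree by \eqref{kms}, since $JpJ=P$. We call a functional $\Lambda$ \emph{admissible} if it is $\langle\,\cdot\,\rangle$, or $\Lambda_{t,e}$ with $0\le t\le\alpha^N$. Such functionals satisfy $\Lambda(O^*)=\overline{\Lambda(O)}$, because $P$ commutes with $\cP$.

Put $N_1=4N+8$. We write $O_1\equiv O_2$ if
\[
\Lambda\big(Z(O_1-O_2)\big)=\cO(\mu^{N_1})
\]
for every polynomial $Z$ in the components of $\Pi$, uniformly over admissible $\Lambda$. For a polynomial $F$ on $\R^d$, the operator $F(\Pi)$ is defined by symmetric ordering. By Lemma~\ref{lem:slow}(iii), reordering costs $\cO(\mu^2)$.

\begin{lemma}\label{lem:red}
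For every $O\in\cP$ there are $G\in\cP$ and a polynomial $\overline O$ on $\R^d$, of bounded degree and with coefficients $\cO(1)$, such that
\[
O\equiv\overline O(\Pi)+\dot G+\cO(\mu).
\]
For a term \eqref{normal} with $(\bj,\bj')\ne0$ one can take $\overline O=0$ and $G=\cO(\mu^2)$. For $O=F(\Pi)\,c(h^1)\cdots c(h^j)$, with $h^i\in\mathfrak k$ of scale $a$, one can take
\begin{equation}\label{explicit}
\overline O=\big\langle\Omega,\phi((h^1)^{\rm in})\cdots\phi((h^j)^{\rm in})\Omega\big\rangle F,\qquad G=-\int_0^{T^{a+1}}O_s\,ds+\cO(\mu^2),
\end{equation}
where $O_s=F(\Pi)\,c(h^1_s)\cdots c(h^j_s)$.
\end{lemma}
\begin{proof}
Modulo $\cO(\mu)$, every $O$ is an integral of terms of the two kinds listed. A term \eqref{normal} with $\bj'\ne0$ is $\equiv\cO(\mu)$, by Lemma~\ref{lem:fast}. If $\bj'=0\ne\bj$, then $O=\dot O/(i\omega|\bj|)+\cO(\mu^2)$.

Consider a term of the second kind. By \eqref{cdot}, $\dot O_s-\partial_sO_s$ is, modulo $\cO(\mu)$, a sum of terms containing a factor $\sq_j\sq_l-s_0\delta_{jl}$. In normal order this factor has no constant part, so these terms are of the first kind. Integrating over $s$ and using \eqref{inc}, we get
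\[
O\equiv F(\Pi)\,\phi(\tilde h^1)\cdots\phi(\tilde h^j)+\dot G+\cO(\mu),
\]
with $G$ as in \eqref{explicit} and incoming functions $\tilde h^i=e^{-iT^{a+1}\epsilon}(h^i)^{\rm in}$.

Now apply Wick's theorem. The fully contracted term is $\overline O(\Pi)$. Every other term contains a normal ordered product of at least one of the operators $A(\tilde h^i)$, $A(\tilde h^i)^*$. If it contains an annihilation operator, it is $\equiv0$ by Lemma~\ref{lem:causal} and \eqref{apriori}. Otherwise we move a creation operator to the left, through $ZF(\Pi)$ and $P$. It commutes with $P$. Its commutator with $p$ is again a creation operator of an incoming function, and its commutator with the fields in $\Pi$ is $O(T^{-l})$ for all $l$. Hence Lemma~\ref{lem:causal} and \eqref{apriori} apply in this case as well.
\end{proof}

By \eqref{Vsplit}, a first consequence is
\begin{equation}\label{Vred}
V\equiv\Pi/M+\dot G+\cO(\mu)
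\end{equation}
for some $G$. Let $\nu$ be the centered Gaussian measure on $\R^d$ with covariance $(M/\beta)\mathbf 1$.

\begin{lemma}\label{lem:maxwell}
For every polynomial $F$ we have $\langle F(\Pi)\rangle=\int F\,d\nu+\cO(\mu)$.
\end{lemma}
\begin{proof}
Let $O$ be symmetric. By Lemma~\ref{lem:x},
\begin{equation}\label{kubo}
\langle i[O,x_j]\rangle=\frac2m\re\int_0^{\beta/2}\langle e^{-s\bK}p_j\Psi,O\Psi\rangle\,ds .
\end{equation}
By \eqref{kms}, the same identity holds with $\zeta_j$ and $\dot\zeta_j$ in place of $x_j$ and $p_j/m$. Subtract the two, and take $O=F(\Pi)$ with $F$ real. By Lemma~\ref{lem:slow}, the left side becomes $\mu^2\langle F_j(\Pi)\rangle+\cO(\mu^3)$, where $F_j$ is the partial derivative of $F$. On the right we may replace $e^{-s\bK}O\Psi$ by $O\Psi$ with an error $\cO(\mu^2)$, because $\dot O=\cO(\mu^2)$. So the right side becomes $\beta\mu^2\re\langle F(\Pi)V_j\rangle+\cO(\mu^3)$. Using \eqref{Vred} and $\langle O\dot G\rangle=-\langle\dot OG\rangle$, we obtain
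\[
\langle F_j(\Pi)\rangle=\frac\beta M\langle(y_jF)(\Pi)\rangle+\cO(\mu).
\]
This recursion determines the moments.
\end{proof}

We can now identify the generator of the Langevin equation,
\[
\mathcal G=\frac\gamma\beta\Delta-\frac\gamma M\,y\cdot\nabla .
\]

\begin{prop}\label{prop:gen}
For every polynomial $F$ there are $G_F,R_F\in\cP$ such that $O_F=F(\Pi)+\mu^2G_F$ satisfies
\begin{equation}\label{gen}
\Lambda(\dot O_F)=\mu^4\Lambda\big((\mathcal GF)(\Pi)+\mu R_F\big)+\cO(\mu^{N_1}),
\end{equation}
uniformly over admissible $\Lambda$.
\end{prop}
\begin{proof}
\underline{\emph{The form of the generator}}: We may assume that $F$ is real. Writing $F$ as a combination of powers of linear forms, and using that double commutators with $\Pi$ are $\cO(\mu^4)$, we find
\begin{equation}\label{chain}
\big(F(\Pi)\big)^{\displaystyle\cdot}=\mu^2\re\big(F_j(\Pi)\xi_j\big)+\cO(\mu^6).
\end{equation}
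By \eqref{xi} and \eqref{Vsplit}, $\xi_j$ equals
\begin{equation}\label{xi0}
\xi^0_j=-c(f^l)\,c(ik_lk_jg)-\frac{\Pi_l}M\,c(ik_lk_jg)+\frac{s_0}2\,c\big(\sR(ik^2k_jv)\big),
\end{equation}
modulo $\cO(\mu)$ and terms \eqref{normal} with $(\bj,\bj')\ne0$. All test functions in \eqref{xi0} lie in $\mathfrak k$, and $\overline{\xi^0_j}=0$ by parity. Applying Lemma~\ref{lem:red} to $\xi$, and twice more to the remainder, gives
\[
\xi\equiv B(\Pi)+\dot G+\cO(\mu^3),\qquad G=-\int_0^T\xi^0_s\,ds+\cO(\mu).
\]
Here $B$ is a polynomial vector field of bounded degree, with coefficients $\cO(\mu)$. The set of admissible functionals is invariant under $O(d)$. After averaging over this group, $B$ is covariant, and thus of the form $y\,B_1(y^2)$.

Multiplying by $F_j(\Pi)$ and using \eqref{chain} for $F_j$, we get
\[
F_j(\Pi)\xi_j\equiv(B\cdot\nabla F)(\Pi)+\big(F_j(\Pi)G_j\big)^{\displaystyle\cdot}-\mu^2F_{jl}(\Pi)\,\xi_lG_j+\cO(\mu^3).
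\]
Apply Lemma~\ref{lem:red} to $\xi_lG_j$, and take real parts. From now on $B$ denotes its real part. For suitable $G_F\in\cP$ we arrive at
\begin{equation}\label{pregen}
\Lambda(\dot O_F)=\mu^2\Lambda\Big(\big(B\cdot\nabla F+\mu^2D_{jl}F_{jl}\big)(\Pi)+\cO(\mu^3)\Big)+\cO(\mu^{N_1}),
\end{equation}
where $D_{jl}$ is the symmetric part of $\re\int_0^T\overline{\xi^0_l\,\xi^0_{j,s}}\,ds$.

\underline{\emph{The noise}}: By \eqref{explicit} and Lemma~\ref{lem:scat}, this average is computed from Wick's formula with the two-point function
\[
\int\big(n_+\,h\,\overline{h'}\,e^{is\epsilon}+n_-\,\bar h\,h'\,e^{-is\epsilon}\big)dk,
\]
evaluated on the functions $f^{\rm in}$. It decays rapidly in $s$. Up to $\cO(\mu)$, the symmetric part $D_{jl}$ is therefore one half of the integral over the whole real line. The terms of \eqref{xi0} that are linear in $c$ do not contribute, because $\epsilon>0$ on $\Sigma$, and the mixed terms vanish since they are odd in the field. In the bilinear term the odd functions $(f^l)^{\rm in}$ pair only with each other. Their two-point function is
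\[
\delta_{ll'}\int\frac{\rho(E)}{|\cM(E)|^2}\big(n_+e^{isE}+n_-e^{-isE}\big)dE .
\]
That of the even functions $ik_lk_jg$, summed over $l$, has the same form, with $k^2\rho(E)$ in place of $\rho/|\cM|^2$. Here $|k|$ and $n_\pm$ are regarded as functions of $E=\epsilon(k)$. Using $\im\cM=\pi\rho$, we get $D_{jl}=D\delta_{jl}+\cO(\mu)$, with
\[
D=2\pi\int n_+n_-\,\frac{k^2\rho^2}{|\cM|^2}\,dE=\frac2\pi\int n_+n_-\,k^2\sin^2\vartheta\,dE=\frac\gamma\beta .
\]

\underline{\emph{The friction}}: Take $\Lambda=\langle\,\cdot\,\rangle$ in \eqref{pregen}. The left side vanishes. By Lemma~\ref{lem:maxwell} and Gaussian integration by parts,
\[
\int\nabla F\cdot\Big(B+\mu^2\frac\gamma My\Big)d\nu=\cO\big(\mu^3+\mu\|B\|\big)\,\|F\|
\]
for all $F$ of bounded degree, where $\|\cdot\|$ is any norm on the coefficients. The vector field in parentheses is a gradient, by covariance. Choosing $\nabla F$ equal to it gives
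\[
\Big\|B+\mu^2\frac\gamma My\Big\|=\cO\big(\mu^3+\mu\|B\|\big).
\]
For small $\varepsilon$ we have $T^C\mu\to0$, and hence $B=-\mu^2\gamma y/M+\cO(\mu^3)$. Inserting this into \eqref{pregen} proves \eqref{gen}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Write $\Lambda_t=\Lambda_{t,e_1}$, and let
\[
I_t(O)=\int_0^t\Lambda_s(O)\,ds,\qquad t_*=\min(t,\alpha).
\]
Note that $I_t(\dot O)=\Lambda_t(O)-\Lambda_0(O)$, and that $\Lambda_t(1)=0$ by rotation invariance.

\underline{\emph{Size of the functional}}: By \eqref{kms} and the spectral theorem,
\[
\|\bK^je^{-\beta\bK/4}O\Psi\|\le C_j\big(\|O\Psi\|+\|O^*\Psi\|\big).
\]
By Lemma~\ref{lem:slow}(i) and \eqref{osc}, $\zeta=-\mu^3\dot\sP/\kappa+\cO(\mu^3)$. Hence $\|e^{-\beta\bK/4}\dot\zeta\Psi\|=\cO(\mu^3)$ and $\|e^{-\beta\bK/4}p\Psi\|=\cO(\mu^2)$. By \eqref{Lam}, for all $O\in\cP$ and all $t$,
\begin{equation}\label{size}
\Lambda_t(O)=\cO(\mu^2),\qquad \Lambda_t(\dot O)=\cO(\mu^2).
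\end{equation}
In the same way, \eqref{Vred} and Lemma~\ref{lem:maxwell} give
\begin{equation}\label{init}
\Lambda_0(\Pi_1)=\mu^2\langle V_1\Pi_1\rangle+\cO(\mu^3)=\mu^2/\beta+\cO(\mu^3).
\end{equation}

\underline{\emph{Time integrals}}: We claim that for every $O\in\cP$ and $0\le t\le\alpha^N$,
\begin{equation}\label{Ibound}
I_t(O)=\cO(\mu^2t_*).
\end{equation}
For $t\le\alpha$ this follows from \eqref{size}. For larger $t$, note that $\mathcal G$ is invertible on polynomials modulo constants. So the polynomial $\overline O$ of Lemma~\ref{lem:red} is a constant plus $\mathcal GF$ for some $F$. By Proposition~\ref{prop:gen}, there are $G,R\in\cP$ with
\[
\Lambda_s(O)=\Lambda_s(\mu^{-4}\dot G+\mu R)+\cO(\mu^{N_1-4}).
\]
Apply the same argument to $R$, and iterate. After $N_1$ steps we have $\Lambda_s(O)=\mu^{-4}\Lambda_s(\dot G)+\cO(\mu^{N_1-4})$ with a new $G\in\cP$. Integrating over $s$ and using \eqref{size} proves \eqref{Ibound}.

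\underline{\emph{Relaxation}}: Let $F(y)=y_1$, $Y(t)=I_t(O_F)$ and $\Gamma=\gamma/(\alpha M)$. Integrating \eqref{gen}, and using \eqref{init} and \eqref{Ibound}, we find
\[
\frac{dY}{dt}=\frac{\mu^2}\beta\big(1+\cO(\mu)\big)-\Gamma Y+\cO(\mu^7t_*),\qquad Y(0)=0 .
\]
Since $(1-e^{-\Gamma t})/\Gamma$ is comparable to $t_*$, and $\mu^4t_*\le1$, it follows that
\[
Y(t)=\frac{\mu^2}\beta\,\frac{1-e^{-\Gamma t}}\Gamma\,\big(1+\cO(\mu)\big).
\]
By Lemma~\ref{lem:slow}(i), \eqref{Vred}, \eqref{size} and \eqref{Ibound}, we have $I_t(p_1/m)=\mu^2Y(t)/M+\cO(\mu^4+\mu^5t_*)$. Therefore
\begin{equation}\label{main}
I_t(p_1/m)=\frac{1-e^{-\Gamma t}}{\beta\gamma}\big(1+\cO(\mu)\big)+\cO(\mu^4),\qquad 0\le t\le\alpha^N .
\end{equation}

\underline{\emph{Conclusion}}: Let $\varrho$ be the spectral measure of $\bK$ in the vector $e^{-\beta\bK/4}p_1\Psi/m$. It is even by \eqref{kms}, and $\Lambda_t(p_1/m)=\int e^{itE}d\varrho(E)$. Since $p/m=\dot\zeta+\cO(\mu^2)$,
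\begin{equation}\label{high}
\int\frac{\cosh(\beta E/2)-1}{E^2}\,d\varrho\le C\int\frac{\cosh(\beta E/2)}{1+E^2}\,d\varrho=\frac C{m^2}\big\|(\bK+i)^{-1}p_1\Psi\big\|^2=\cO(\mu^2).
\end{equation}
By \eqref{kubo} and \eqref{high},
\[
\sigma(\eta)=\beta\int\frac\eta{\eta^2+E^2}\,\frac{\sinh(\beta E/2)}{\beta E/2}\,d\varrho=\beta\eta\int_0^\infty e^{-\eta t}I_t(p_1/m)\,dt+\cO(\eta\mu^2).
\]
We use \eqref{main} with $N+1$ in place of $N$. For $\eta\ge\alpha^{-N}$, the times $t>\alpha^{N+1}$ contribute an exponentially small amount, because $|I_t(p_1/m)|\le Ct$. This gives
\[
\sigma(\eta)=\frac{1+\cO(\mu)}{\gamma+\alpha M\eta}+\cO(\mu^4+\eta\mu^2).
\]
For $\eta\le\mu^2$, the last term is $\cO(\mu^2)$ relative to the first. The total relative error is thus at most $CT^C\mu$. Its exponent depends on $N$ but not on $\varepsilon$, and we choose $\varepsilon$ so small that $T^C\le\alpha^\theta$. \qed

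\subsection{Proof of Theorem \ref{thm2}}
By \eqref{kms}, rotation invariance and \eqref{high},
\[
\big\langle|x(t)-x(0)|^2\big\rangle=2d\int\frac{1-\cos Et}{E^2}\,\cosh(\beta E/2)\,d\varrho=2d\int_0^tI_s(p_1/m)\,ds+\cO(\mu^2).
\]
Inserting \eqref{main}, we see that the right side equals
\[
\frac{2d}{\beta\gamma}\Big(t-\frac{1-e^{-\Gamma t}}\Gamma\Big)\big(1+\cO(\mu)\big)+\cO(\mu^4t+\mu^2).
\]
The main term is comparable to $\mu^4t\,t_*$. For $t\ge\mu^{-2}$, the last term is therefore $\cO(\mu^2)$ relative to it. We conclude by choosing $\varepsilon$ as above. \qed

\end{document}
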